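\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[$t$-designs over finite fields]{Explicit families of $t$-designs over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit family of nontrivial simple $t$-designs over $\F_q$ for every strength $t$ and every prime power $q$. It includes $t$-$(6t,3t,\lambda)_q$ designs. For $t\ge4$, such designs were known to exist only through probabilistic arguments, and Fazeli, Lovett and Vardy asked for an efficient algorithm producing them. Our family solves their problem. With a second construction, we obtain a deterministic polynomial time algorithm for all $q$, all $t\ge2$, all $v\ge64t^3$, and every block dimension $k$ with $t<k<v-t$.
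\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the construction of designs over finite fields, also called subspace designs, of arbitrarily large strength. These objects were introduced in the 1970s by Cameron \cite{cameron} and Delsarte \cite{delsarte76}, among others, and they have received much attention lately because of their connection with network coding. Thomas \cite{thomas} found the first nontrivial examples of strength two. Further families of strength two are due to Suzuki \cite{suzuki92}, Itoh \cite{itoh}, and Braun, Kiermaier, Kohnert and Laue \cite{bkkl}, and the first example of strength three was found by computer in \cite{bkl}. We refer to \cite{bkw} for a survey and to \cite{wzw} for a recent account of the direct constructions.

Let $V$ be a $v$-dimensional vector space over $\F_q$. A set $\cM$ of $k$-subspaces of $V$, called {\it blocks}, is a {\it $t$-$(v,k,\lambda)_q$ design} if every $t$-subspace of $V$ lies in exactly $\lambda$ blocks. Thus all our designs are simple, that is, without repeated blocks. A design is {\it nontrivial} if it is nonempty and does not consist of all $k$-subspaces. By Kantor's theorem \cite{kantor} that the incidence matrix of $t$-subspaces and $k$-subspaces has full rank, a nontrivial design must satisfy $t<k<v-t$.

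For designs on sets, Teirlinck \cite{teirlinck} constructed nontrivial simple examples for every $t$. Over finite fields, Ray-Chaudhuri and Singhi \cite{rcs} treated the case where blocks may be repeated, and there are two general existence theorems for simple designs. Fazeli, Lovett and Vardy \cite{flv} used the probabilistic method of \cite{klp} to show that nontrivial designs with at most $q^{12(t+1)v}$ blocks exist when $k>12(t+1)$ and $v\ge ckt$, where $c$ is a large constant. Keevash, Sah and Sawhney \cite{kss} proved by a randomized construction that, for $k>t$, the divisibility conditions suffice once $v$ is large in terms of $q$, $k$ and $\lambda$. Neither proof exhibits a design, and to our knowledge no explicit nontrivial design with $t\ge4$ has been published. Problem $(\star)$ of \cite{flv} asks for an efficient algorithm that produces nontrivial simple designs for large $t$.

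In this paper we solve that problem. In Section 2 we write down a nontrivial $t$-$(v,k,\lambda)_q$ design whenever
\begin{equation}\label{range}
2t<k\le \frac v2\qquad\text{and}\qquad (k-2t)(v-k-t)\ge\frac{t(3t+1)}2 .
\end{equation}
It has fewer than $q^{2tv}$ blocks, and membership in it can be tested in time polynomial in $v$ and $\log q$. The range \eqref{range} contains the range of \cite{flv}. It also allows $v=6t$, which neither existence theorem reaches, and which is within a factor three of the necessary bound $v\ge2t+2$. In Section 3 we treat the block dimensions $t<k\le2t$. Together, the two constructions give a deterministic algorithm for every $k$ with $t<k<v-t$ as soon as $v\ge64t^3$, a threshold that does not depend on $q$.

Our approach resembles the one by which Feng, Momihara and Xiang \cite{fmx} constructed $m$-ovoids of $Q(4,q)$. Taking unions of orbits of a prescribed group is standard \cite{km}, but one usually wants a group with few orbits. In \cite{fmx} the group has only medium size, its many orbits are selected according to their position relative to special subspaces, and the result is verified algebraically. We make the same choice here. The unipotent group attached to a subspace $S$ leads to equations that can be solved in closed form, but the solution asks for a fraction of each orbit. We therefore prescribe a much smaller subgroup, given by a Gabidulin code \cite{delsarte78,gabidulin}. It has the same orbits as the large group on $t$-subspaces, while on $k$-subspaces its orbits are short enough to realize the fractions.

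Several ingredients have appeared before. The orbits of blocks complementary to $S$ are lifted rank-metric codes, whose design properties were studied by Etzion and Silberstein \cite{es}. Braun \cite{braun} used Borel subgroups to obtain $t$-wise balanced designs with two block dimensions. Realizing fractional weights by parts of a partition into orthogonal arrays is in the spirit of \cite{teirlinck}. Finally, our linear system is a form of the intersection equations of \cite{kp}, and its special case $\dim S=t$ occurs in \cite{flv}.

\section{A family of $t$-designs with $k>2t$}

We write $[m]=(q^m-1)/(q-1)$ and $[m]!=[1][2]\cdots[m]$, and we denote the Gaussian coefficient by $\gb mr$. It is zero for $r>m$. We will often use the standard estimates
\[
[m]<q^m,\qquad q^{r(m-r)}\le\gb mr<4q^{r(m-r)}\quad(0\le r\le m).
\]
Throughout the paper $1\le t<k$, and
\[
n=k-t,\qquad P=[n+1][n+2]\cdots[n+t].
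\]

\subsection{The model of $V$ and the group $G$}\label{model}

Write $V=E\oplus S$, where $\dim E=k$ and $\dim S=s=v-k\ge t$, and let $\pi$ be the projection onto $E$. For subspaces $A\le S$ and $B\le E$, put
\[
\cC(A,B)=\{U\le V\mid U\cap S=A,\ \pi(U)=B\}.
\]
We call $\cC(A,B)$ a {\it class}, and we call $\dim A$ the {\it type} of the class and of its members. The members have dimension $\dim A+\dim B$. They correspond bijectively to the maps $\phi\in\Hom(B,S/A)$, by
\[
U=\{x+y\mid x\in B,\ y\in\phi(x)\}.
\]
In particular, a class of $k$-subspaces of type $j$ has $q^{(k-j)(s-j)}$ members.

For $f\in\Hom(E,S)$, let $\tau_f$ be the linear map $x+y\mapsto x+y+f(x)$, where $x\in E$ and $y\in S$. These maps form a group $\widehat G$. Since $\tau_f$ adds $f|_B \bmod A$ to $\phi$, the classes are the orbits of $\widehat G$ on subspaces.

When $s\ge k$, we identify $S$ with $\F_{q^s}$, and $E$ with a $k$-dimensional $\F_q$-subspace of a second copy of $\F_{q^s}$. The group that we prescribe is
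\[
G=\{\tau_f\mid f(x)=c_0x+c_1x^q+\cdots+c_{t-1}x^{q^{t-1}},\ c_i\in\F_{q^s}\}.
\]

\begin{lemma}\label{group}
Let $s\ge k$. The group $G$ has order $q^{ts}$, and for every $B_0\le E$ with $\dim B_0\le t$, its polynomials restrict to all elements of $\Hom(B_0,S)$. On a class of $k$-subspaces, all $G$-orbits have the same length, which divides $q^{ts}$. On $\cC(0,E)$ this length is $q^{ts}$.
\end{lemma}

\begin{proof}
Choose a $t$-subspace $B_1$ with $B_0\le B_1\le E$. A nonzero polynomial $f$ as above has at most $q^{t-1}$ roots, so it does not vanish on $B_1$. Hence restriction maps the $q^{ts}$ polynomials injectively, and thus bijectively, onto $\Hom(B_1,S)$. This proves the first sentence. The $G$-orbits on $\cC(A,B)$ are the cosets of the subspace
\[
\Gamma(A,B)=\{f|_B \bmod A\mid\tau_f\in G\}
\]
of $\Hom(B,S/A)$. This subspace is a homomorphic image of $G$, and it is isomorphic to $G$ when $(A,B)=(0,E)$.
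\end{proof}

The next lemma says that a union of $G$-orbits covers the $t$-subspaces in exactly the same proportions as the class containing it.

\begin{lemma}\label{count}
Let $\cC(A,B)$ be a class of $k$-subspaces of type $j$. Let $\cX$ be either the whole class or, when $s\ge k$, a union of $G$-orbits in it. A $t$-subspace $W\in\cC(A_0,B_0)$ of type $i$ lies in exactly
\[
|\cX|\,q^{-(t-i)(s-j)}
\]
members of $\cX$ if $A_0\le A$ and $B_0\le B$, and in none otherwise.
\end{lemma}

\begin{proof}
The two inclusions are clearly necessary, so assume that they hold. Let $W$ correspond to $\phi_0\in\Hom(B_0,S/A_0)$. The subspace corresponding to $\phi$ contains $W$ if and only if $\phi|_{B_0}=\phi_0\bmod A$. The restriction map $\cX\to\Hom(B_0,S/A)$ commutes with the action of $\widehat G$, respectively $G$. This group is transitive on $\Hom(B_0,S/A)$, in the case of $G$ by Lemma~\ref{group}. Therefore all $q^{(t-i)(s-j)}$ fibers have the same size.
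\end{proof}

For given $A_0$ and $B_0$ there are $\gb{s-i}{j-i}$ choices of $A$ and $\gb{n+i}{j}$ choices of $B$ in Lemma~\ref{count}. Suppose that we select such a set $\cX$ of size $N_j$ in every class of $k$-subspaces of type $j$, for $0\le j\le t$, and nothing in the other classes. Then a $t$-subspace of type $i$ lies in exactly
\begin{equation}\label{system}
\sum_{j=i}^t a_{ij}N_j
\end{equation}
selected subspaces, where
\[
a_{ij}=q^{-(t-i)(s-j)}\gb{s-i}{j-i}\gb{n+i}{j}.
\]
For $0\le j\le l\le t$, we put $r=l-j$ and define
\begin{equation}\label{bdef}
b_{jl}=(-1)^r q^{(t-l)(s-j)+\binom{r+1}2}\gb{s-j}{r}\frac{[j]!\,[n]}{[n+r][n+r+1]\cdots[n+l]}.
\end{equation}
The denominator divides $[n]P$, so $Pb_{jl}$ is an integer.

\begin{lemma}\label{inverse}
The upper triangular matrices $(a_{ij})$ and $(b_{jl})$ are inverse to each other.
\end{lemma}

\begin{proof}
Fix $i\le l$. For $i\le j\le l$ put $u=j-i$, $r=l-j$ and $d=u+r=l-i$. The exponent of $q$ displayed in $a_{ij}b_{jl}$ is
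\[
-d(s-j)+\binom{r+1}2=-d(s-i)+\binom{d+1}2+\binom u2 .
\]
Expanding the remaining factors into $q$-factorials, we obtain
\[
a_{ij}b_{jl}=C\,(-1)^rq^{\binom u2}\gb nu\gb{n+r-1}{r},\qquad
C=q^{-d(s-i)+\binom{d+1}2}\frac{[s-i]!\,[n+i]!}{[s-l]!\,[n+l]!}.
\]
(Both sides vanish if $u>n$.) The constant $C$ does not depend on $j$, and it equals $1$ if $d=0$. By the $q$-binomial theorem,
\[
\sum_{u\ge0}q^{\binom u2}\gb nu z^u=\prod_{e=0}^{n-1}(1+q^ez),\qquad
\sum_{r\ge0}(-1)^r\gb{n+r-1}r z^r=\prod_{e=0}^{n-1}(1+q^ez)^{-1}.
\]
The product of these two series is $1$. Comparing the coefficients of $z^d$ gives $\sum_j a_{ij}b_{jl}=\delta_{il}$.
\end{proof}

\subsection{The description of the set $\cM$}

For the rest of this section we assume \eqref{range}. Thus $s\ge k$, and the integer
\[
\kappa=(k-2t)(s-t)-\frac{t(3t+1)}2
\]
is nonnegative. Define the integers
\[
m_j=P\,(b_{jj}+b_{j,j+1}+\cdots+b_{jt}),\qquad 0\le j\le t.
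\]
We will take $m_jq^{ts}$ blocks from each class of type $j$. We first check that this is possible.

\begin{lemma}\label{fit}
For $0\le j\le t$ we have $0<m_jq^{ts}\le q^{(k-j)(s-j)-\kappa}$.
\end{lemma}

\begin{proof}
For $j\le l<t$ and $r=l-j$, formula \eqref{bdef} gives
\[
\left|\frac{b_{j,l+1}}{b_{jl}}\right|
=q^{r+1-(s-j)}\cdot\frac{q^{s-j-r}-1}{q^{r+1}-1}\cdot\frac{[n+r]}{[n+r+j+1]}
<\frac{q}{q^{r+1}-1}\cdot q^{-j-1}\le1 .
\]
So the terms defining $m_j$ alternate in sign and decrease strictly in absolute value. It follows that
\[
0<m_j\le Pb_{jj}=q^{(t-j)(s-j)}[j]!\,[n+j+1]\cdots[n+t]\le q^{(t-j)(s-j+n)+\binom{t+1}2}.
\]
It remains to note that
\[
(k-j)(s-j)-ts-(t-j)(s-j+n)-\binom{t+1}2=ns-ts-tn-\binom{t+1}2=\kappa. \qedhere
\]
\end{proof}

Any choice of $G$-orbits with the right total size would now do, and we fix one. Choose bases of $E$ and $S$, and number the elements of $\F_q$ by $0,\dots,q-1$. Let $U\in\cC(A,B)$ be a $k$-subspace of type $j$. The reduced echelon forms of $A$ and $B$ identify $\Hom(B,S/A)$ with $\F_q^{(k-j)(s-j)}$. Put $g(U)=\dim\Gamma(A,B)$, so that $g(U)\le ts$. Reduce the vector $\phi$ of $U$ modulo the reduced echelon basis of $\Gamma(A,B)$, and read its non-pivot coordinates as the base $q$ digits of an integer $\ind(U)$. In this way the $G$-orbits in the class are numbered from $0$ to $q^{(k-j)(s-j)-g(U)}-1$. We define
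\begin{equation}\label{Mdef}
\cM=\bigcup_{j=0}^t\left\{U\;\middle|\;\dim U=k,\ \dim(U\cap S)=j,\ \ind(U)<m_jq^{ts-g(U)}\right\}.
\end{equation}

\begin{thm}\label{main1}
Let $q$ be a prime power and let $t,k,v$ satisfy \eqref{range}. The set $\cM$ is a nontrivial $G$-invariant $t$-$(v,k,\lambda)_q$ design with
\[
\lambda=q^{t(v-k)}[k][k-1]\cdots[k-t+1],
\]
and $|\cM|=q^{t(v-k)}[v][v-1]\cdots[v-t+1]<q^{t(2v-k)}$. Given the field $\F_{q^s}$, one can decide whether a subspace belongs to $\cM$ in deterministic time polynomial in $v$ and $\log q$, and one can list $\cM$ in such time per block.
\end{thm}

\begin{proof}
By Lemma~\ref{fit}, $\cM$ meets every class of $k$-subspaces of type $j\le t$ in a union of $G$-orbits of total size $N_j=m_jq^{ts}$. By \eqref{system} and Lemma~\ref{inverse}, a $t$-subspace of type $i$ lies in exactly
\[
\sum_{j=i}^ta_{ij}m_jq^{ts}=q^{ts}P\sum_{l=i}^t\sum_{j=i}^la_{ij}b_{jl}=q^{ts}P=\lambda
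\]
blocks, whatever the value of $i$. The design is nontrivial since $\lambda>0$ and no $k$-subspace of type $t+1$ is a block. The number of blocks is $\lambda\gb vt/\gb kt$.

The space $\Gamma(A,B)$ is spanned by the images of $ts$ basis polynomials, and the integers $m_j$ have $O(v^2\log q)$ bits. So the conditions in \eqref{Mdef} can be checked by a few row reductions of matrices of size polynomial in $v$. To list $\cM$, we run through the echelon forms of $A$ and $B$, the permitted values of $\ind$, and the elements of $\Gamma(A,B)$.
\end{proof}

\begin{remark}\rm
1. The choice $k=3t$, $v=6t$ satisfies \eqref{range} for every $t$. For example, we obtain a $4$-$(24,12,q^{48}[12][11][10][9])_q$ design for every $q$. The choice $k=2t+1$ is allowed as soon as $v\ge(3t^2+7t+2)/2$.

2. For $(q,t,k,v)=(2,2,6,12)$ we have $(m_0,m_1,m_2)=(2800728,1086,3)$. There are $1$, $63^2$ and $651^2$ classes of types $0$, $1$ and $2$, and indeed $m_0+63^2m_1+651^2m_2=4095\cdot2047$, in agreement with the formula for $|\cM|$.

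3. By Lemma~\ref{fit}, we may use consecutive intervals of values of $\ind$ to obtain $q^\kappa$ pairwise disjoint designs with the parameters of $\cM$.
\end{remark}

\section{A family of $t$-designs with $t<k\le2t$}

The construction of Section 2 needs $k>2t$ in order to split the classes of type $t$. For smaller $k$ we only use orbits of type $0$, which exist in abundance for every $k>t$. These orbits miss the $t$-subspaces that meet $S$. We compensate by letting $S$ run through the blocks of a design from Theorem~\ref{main1}. The main task is then to keep the chosen orbits disjoint.

In this section $t\ge2$, $t<k\le2t$ and $v\ge64t^3$. We put
\[
h=8t^2,\quad K=k+t,\quad \beta=\gb Kt,\quad\gamma=\beta\gb kt,\quad D=q^{nt+\binom t2}P,\quad\Lambda=vq^{2th}.
\]
Since $n\le t$ and $v\ge512$, we have
\begin{equation}\label{sizes}
\beta\le q^{2t^2+2},\qquad\gamma\le q^{3t^2+4},\qquad D\le q^{3t^2},\qquad v\le q^{v/32}.
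\end{equation}

We begin with a way of making small corrections inside a $K$-dimensional space. Local inverses of this kind go back to Wilson \cite{wilson}. Their $q$-analog is used in \cite{flv}, and in \cite{kss} it serves, as it does here, to correct a nearly regular family.

\begin{lemma}\label{local}
Let $\sigma$ be a function from the $t$-subspaces of a $K$-dimensional space to $\{-1,0,1\}$. There is an integer-valued function $w$ on the $k$-subspaces such that $0\le w\le2\beta D$ and
\[
\sum_{U\ge W}w(U)=D\,(\gamma+\sigma(W))\quad\text{for every $t$-subspace $W$.}
\]
\end{lemma}

\begin{proof}
Fix a $t$-subspace $W$ and apply Section~\ref{model} with $S=W$ and $s=t$. For a $k$-subspace $U$ of type $j=t-r$, put
\[
z_W(U)=Db_{jt}\,q^{-(k-j)(t-j)}=(-1)^rDq^{-nr-\binom r2}\frac{[j]!\,[n]}{[n+r]\cdots[n+t]}.
\]
This is an integer of absolute value at most $D$. Each class of type $j$ has total weight $Db_{jt}$. By Lemmas~\ref{count} and~\ref{inverse}, the sum of $z_W(U)$ over all $U$ containing a $t$-subspace $W'$ of type $i$ is $D\sum_ja_{ij}b_{jt}=D\delta_{it}$. That is, the sum is $D$ if $W'=W$, and $0$ otherwise. There are $\beta$ subspaces $W$, and each lies in $\gb kt$ subspaces $U$. Hence $w=\beta D+\sum_W\sigma(W)z_W$ has the required properties.
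\end{proof}

Now let $V$ have dimension $v$, and fix a $2h$-subspace $Y$ of $V$. Let $\cT$ be the $t$-design in $Y$ with block dimension $h$ given by Theorem~\ref{main1}, and put $L=|\cT|<q^{3th}$. For $T\in\cT$ and an $(h+K)$-subspace $H$ containing $T$, we define the {\it cell}
\[
\cK(T,H)=\{U\le H\mid\dim U=k,\ U\cap T=0\}.
\]

\begin{lemma}\label{cells}
There are sets $\cH_T$, $T\in\cT$, of $(h+K)$-subspaces containing $T$ with the following properties.
\begin{enumerate}
\item The cells $\cK(T,H)$, with $T\in\cT$ and $H\in\cH_T$, are pairwise disjoint.
\item If $W$ is a $t$-subspace with $W\cap T=0$, then the number $d(T,W)$ of members of $\cH_T$ containing $W$ satisfies $|d(T,W)-\Lambda|\le\Lambda/(4\gamma)$.
\end{enumerate}
These sets can be found deterministically in time $q^{O(tv)}$.
\end{lemma}

\begin{proof}
We treat the blocks $T$ one after another, and build each $\cH_T$ in rounds.

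\medskip
{\it The choices in a round.} For each subspace $S$ of codimension $K$ in $V/T$, fix a model as in Section~\ref{model}, with $K$ in place of $k$. Let $\Omega$ be the set of pairs $(S,\cL)$, where $\cL$ is a $G$-orbit on the complements of $S$. Then $|\Omega|\le 4q^{2Kv}$. By Lemmas~\ref{group} and~\ref{count}, a $t$-subspace of $V/T$ lies in exactly one member of $\cL$ if it meets $S$ trivially, and in none otherwise. For a uniformly random element of $\Omega$, a given $t$-subspace is therefore covered with probability
\[
\rho=\prod_{i=0}^{t-1}\frac{q^{v-h}-q^{v-h-K+i}}{q^{v-h}-q^i}\ge1-\sum_{i=0}^{t-1}q^{i-K}\ge\frac12 .
\]
Moreover, all $K$-subspaces of $V/T$ are equally likely to belong to $\cL$. So, given that a $t$-subspace is covered, the member of $\cL$ covering it is uniformly distributed among the $K$-subspaces containing it.

We perform $R=\lceil\Lambda/\rho\rceil\le2\Lambda$ rounds for each $T$. Call a $k$-subspace {\it used} if it belongs to a cell accepted in an earlier round, for this or an earlier $T$. In each round we choose $(S,\cL)\in\Omega$, and we accept into $\cH_T$ every $H$ with $H/T\in\cL$ whose cell has no used member. No $t$-subspace of $V$ lies in members of two cells of the same round. Hence (1) holds, however the choices are made. For the same reason, at any time each $t$-subspace lies in at most
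\[
\Theta=LR\gb{h+k}{n}<4LRq^{n(h+t)}
\]
used subspaces.

\medskip
{\it Rejections are rare.} Let $W$ be a $t$-subspace with $W\cap T=0$, and let $H$ be a uniformly random $(h+K)$-subspace containing $W+T$. We bound the probability $\delta$ that $\cK(T,H)$ has a used member $U$. Since $U\cap T=0$, the dimension $a$ of $U\cap(W+T)$ is at most $t$. For each $a$ there are at most $\gb{h+t}a\gb{v-a}{t-a}\Theta$ such used subspaces. Now $H/(W+T)$ is a random $k$-subspace of a space of dimension $v-h-t$, so it contains a given $(k-a)$-subspace with probability at most $q^{-(k-a)(v-h-K)}$. Furthermore,
\begin{align*}
&a(h+t-a)+(t-a)(v-t)-(k-a)(v-h-K)\\
&\qquad=a(h+t-a)+(t-a)(h+k)-n(v-h-K)\le t(h+k)-n(v-h-K).
\end{align*}
Summing over $a$, and using $n\ge1$ and $LR\le2vq^{5th}$, we get
\[
\delta\le64(t+1)LR\,q^{t(h+k)-n(v-2h-K-t)}\le128(t+1)\,v\,q^{48t^3+18t^2+4t-v}.
\]
Put $\varepsilon=1/(32\gamma)$. By \eqref{sizes} and $t\ge2$,
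\[
\delta/\varepsilon\le v\,q^{48t^3+21t^2+5t+16-v}\le q^{62t^3-31v/32}\le1 .
\]

\medskip
{\it The rule for choosing.} We use a pessimistic estimator in the sense of Raghavan \cite{raghavan}. Let $X_r(W)=1$ if some $H$ accepted in round $r$ for $T$ contains $W$, and let $X_r(W)=0$ otherwise. Put
\[
\Phi_r=\sum_W\left(\prod_{i=1}^r\bigl(1+\varepsilon(X_i(W)-\rho)\bigr)+\prod_{i=1}^r\bigl(1-\varepsilon(X_i(W)-\rho)\bigr)\right),
\]
where $W$ runs through the $t$-subspaces with $W\cap T=0$. All terms are positive, and $\Phi_0\le2q^{tv}$. By the previous two steps, whatever happened before round $r$, the average of $X_r(W)-\rho$ over $\Omega$ lies in $[-\varepsilon,0]$. So the average of $\Phi_r$ is at most $(1+\varepsilon^2)\Phi_{r-1}$. In round $r$ we choose an element of $\Omega$ that minimizes $\Phi_r$. Then $\Phi_R\le2q^{tv}\exp(\varepsilon^2R)$. Since $1+z\ge\exp(z-z^2)$ for $|z|\le1/2$, it follows that
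\[
\varepsilon\,|d(T,W)-\rho R|\le\ln(2q^{tv})+2\varepsilon^2R\le tvq+4\varepsilon^2\Lambda .
\]
As $|\rho R-\Lambda|\le1$, we obtain
\[
|d(T,W)-\Lambda|\le1+32\gamma tvq+\frac{\Lambda}{8\gamma}\le\frac{\Lambda}{4\gamma}.
\]
The last inequality holds because $512\gamma^2tq\le q^{6t^2+t+18}\le q^{2th}$. This proves (2).

Finally, there are $LR\le q^{O(v)}$ rounds. In each of them we compute, for every element of $\Omega$, the accepted cells and the rational number $\Phi_r$, which has $q^{O(v)}$ bits. Since $K\le3t$ and a cell has $q^{O(t^3)}$ members, the total time is $q^{O(tv)}$.
\end{proof}

It remains to decide how many orbits to take from each cell. For $0\le a\le t$, put
\[
\nu_a=\prod_{i=0}^{a-1}(q^{2h}-q^i)\prod_{i=a}^{t-1}(q^{2h}-q^{h+i}).
\]
The proportion of all $h$-subspaces of $Y$ that meet a given $a$-subspace $Z$ of $Y$ trivially is $\nu_0/\nu_a$. By M\"obius inversion in the lattice of subspaces of $Z$, this proportion is determined by the proportions of $h$-subspaces containing the various subspaces of $Z$. These are the same for the $t$-design $\cT$ as for the set of all $h$-subspaces. Hence, writing $a(W)=\dim(W\cap Y)$ for a $t$-subspace $W$ of $V$, we have
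\begin{equation}\label{avoid}
|\{T\in\cT\mid W\cap T=0\}|=L\nu_0/\nu_{a(W)}.
\end{equation}
We also have $1-q^{t-h}\le\nu_aq^{-2th}\le1$ and $4\gamma\le q^{h-t}$, so $|v\nu_a-\Lambda|\le\Lambda/(4\gamma)$.

Fix $T\in\cT$. For each $t$-subspace $W$ with $W\cap T=0$, consider the integer
\[
\eta(T,W)=\gamma\bigl(v\nu_{a(W)}-d(T,W)\bigr).
\]
Since $T\le Y$, it depends only on the image $\overline W$ of $W$ in $V/T$. By Lemma~\ref{cells}, $|\eta(T,W)|\le\Lambda/2\le d(T,W)$. We can therefore choose values $\sigma_H(\overline W)\in\{-1,0,1\}$, one for each $H\in\cH_T$ containing $W$, whose sum is $\eta(T,W)$. For each $H\in\cH_T$, let $w_H$ be the function on the $k$-subspaces of $H/T$ that Lemma~\ref{local} associates with $\sigma_H$.

Let $J/T$ be a $k$-subspace of $H/T$. We apply Section~\ref{model} to the space $J$, with $S=T$. By Lemmas~\ref{group} and~\ref{count}, the complements of $T$ in $J$ split into $q^{nh}$ orbits, and each orbit covers every $t$-subspace of $J$ meeting $T$ trivially exactly once. By \eqref{sizes},
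\[
0\le w_H(J/T)\le q^{5t^2+3}\le q^{nh}.
\]
We take the first $w_H(J/T)$ of these orbits. Let $\cM'$ be the union of the orbits taken, over all $T$, $H$ and $J$.

\begin{thm}\label{main2}
Let $q$ be a prime power, and let $t\ge2$, $t<k\le2t$ and $v\ge64t^3$. The set $\cM'$ is a nontrivial $t$-$(v,k,\lambda)_q$ design with $\lambda=D\gamma vL\nu_0\le vq^{44t^3}$. It can be computed deterministically in time $q^{O(tv)}$.
\end{thm}

\begin{proof}
A block taken for $(T,H,J)$ lies in $\cK(T,H)$ and spans $J$ together with $T$. Since the cells are disjoint, no block is taken twice. Let $W$ be a $t$-subspace of $V$. If $W\cap T\ne0$, then no block taken for $T$ contains $W$. If $W\cap T=0$, then the number of blocks taken for $T$ that contain $W$ is
\begin{align*}
\sum_{\substack{H\in\cH_T\\ H\ge W}}\ \sum_{W+T\le J\le H}w_H(J/T)
&=\sum_{\substack{H\in\cH_T\\ H\ge W}}D\bigl(\gamma+\sigma_H(\overline W)\bigr)\\
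&=D\bigl(\gamma\, d(T,W)+\eta(T,W)\bigr)=D\gamma v\nu_{a(W)}.
\end{align*}
By \eqref{avoid}, $W$ lies in exactly $D\gamma vL\nu_0$ blocks altogether. Using \eqref{sizes}, we get
\[
0<\lambda\le vq^{40t^3+6t^2+4}\le vq^{44t^3}\le q^{23v/32}<q^{v-k}\le\gb{v-t}{k-t},
\]
so the design is nontrivial. The running time follows from Lemma~\ref{cells} and the explicit formulas above.
\end{proof}

We can now combine the two families.

\begin{cor}\label{all}
There is a deterministic algorithm which, given a prime power $q$ and integers $t\ge2$, $v\ge64t^3$ and $k$ with $t<k<v-t$, outputs a nontrivial $t$-$(v,k,\lambda)_q$ design with fewer than $q^{2tv}$ blocks. Its running time is bounded by a fixed polynomial in the number of blocks.
\end{cor}

\begin{proof}
If $t\le k\le v-t$, then the orthogonal complements of the blocks of a $t$-design, with respect to a nondegenerate bilinear form, again form a $t$-design \cite{suzuki90}. So we may assume that $k\le v/2$. If $k>2t$, then \eqref{range} holds and we use Theorem~\ref{main1}. Otherwise we use Theorem~\ref{main2}, which gives at most $4\lambda q^{t(v-k)}<q^{2tv}$ blocks. The field extensions needed can be found by exhaustive search in time $q^{O(v)}$. In both cases the total time is $q^{O(tv)}$, while the design has at least $\gb vt/\gb kt\ge q^{tv/2}$ blocks.
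\end{proof}

\section{Remarks and Open Problems}

Corollary~\ref{all} covers every block dimension for which a nontrivial design can exist. In particular, for each $t\ge2$ the single dimension $v=64t^3$ carries a nontrivial $t$-$(v,t+1,\lambda)_q$ design for all $q$. We have made no attempt to optimize this bound. Our designs have large index, so they do not replace the existence theorem of \cite{kss}, and the explicit construction of $q$-Steiner systems of large strength remains open.

Two further questions arise. First, the designs of Section 3 come from a search, and it would be desirable to have a closed description like \eqref{Mdef} for $t<k\le2t$, preferably with $v$ linear in $t$. Secondly, the index of every design in a partition of all $k$-subspaces into designs of equal index divides $\gb{v-t}{k-t}$, and is therefore prime to $q$. The indices obtained here are divisible by $q$. An explicit construction of such partitions, known as large sets \cite{bkkl}, for every $t$ will thus need an additional idea.

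\end{document}
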